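\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}

\title[Cyclic vectors in Bergman spaces]{Dyadic entropy, optimal approximants,
and cyclic vectors in Bergman spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{30H20 (primary); 47A16, 31A05, 35J61 (secondary)}

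\begin{document}

\begin{abstract}
We characterize the cyclic vectors of the standard weighted Bergman spaces of
the disk, for all exponents $0<p<\infty$. In particular, for every $\alpha<0$
we determine the functions $f$ in the Dirichlet-type space $D_\alpha$ whose
optimal approximants satisfy $\|p_nf-1\|_\alpha\to0$. The criterion involves
only the averages of $|f|^p$ over Whitney boxes, through an entropy that
extends the Beurling--Carleson entropy of a closed set. It identifies exactly
what must be added to Korenblum's condition on the singular measure of $f$.
We also give an equivalent test in terms of a recursion on the dyadic tree.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to decide, from the size of an analytic function $f$
on the unit disk $\DD$, whether polynomial multiples of $f$ can approximate
the constant $1$ in a Bergman norm. For $0<p<\infty$ and $\beta>0$, let
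$B^p_\beta$ be the space of analytic functions on $\DD$ with
\[
\|f\|^p=\int_\DD|f(z)|^p(1-|z|^2)^{\beta-1}\,dA(z)<\infty .
\]
Thus $B^p_1$ is the classical Bergman space $A^p$. The Dirichlet-type space
$D_\alpha$, normed by $\|\sum a_kz^k\|_\alpha^2=\sum(k+1)^\alpha|a_k|^2$, is
$B^2_{-\alpha}$ with an equivalent norm whenever $\alpha<0$. Background can be
found in \cite{DS,HKZ}.

\begin{definition}
Let $[f]$ be the closure of the polynomial multiples of $f$. The function $f$
is \emph{cyclic} if $1\in[f]$, that is, if $[f]$ is the whole space. For
$f\in D_\alpha$, the $n$th \emph{optimal approximant} $p_n$ is the minimizer of
$\|qf-1\|_\alpha$ over polynomials $q$ of degree at most $n$.
\end{definition}

So $f$ is cyclic in $D_\alpha$ exactly when $\|p_nf-1\|_\alpha\to0$.
B\'en\'eteau, Khavinson, Liaw, Seco and Sola \cite{BKLSS} expressed this
property through orthogonal polynomials and reproducing kernels. In the Hardy
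space they turned Levinson's algorithm into a recursive test for outer
functions, and they asked for a counterpart in other spaces. Behind this
question lies a basic open problem on Bergman spaces: what replaces Beurling's
description of the cyclic vectors of $H^2$? (For the Dirichlet space, the answer
proposed by Brown and Shields \cite{BS} was recently disproved in \cite{CFG}.)

Let us recall what is known. Cyclic functions have no zeros. Korenblum
\cite{K77} attached to every zero-free $f$ of polynomial growth a
\emph{$\kappa$-singular measure} $\sigma_f$, which lives on Beurling--Carleson
sets. His theorem, together with that of Brown and Korenblum \cite{BK}, gives
the following for zero-free $f\in B^p_\beta$ (see also \cite[Chapter 7]{HKZ}):
\begin{equation}\label{eq:Kor}
\sigma_f=0\iff f\text{ is cyclic in }B^p_{\beta'}\text{ for some }\beta'>\beta .
\end{equation}
This settles the problem for functions that grow more slowly than the space
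allows, and it contains the Korenblum--Roberts theorem on singular inner
functions \cite{K81,Ro}. Korenblum conjectured that $\sigma_f=0$ implies
cyclicity in the space itself. Borichev and Hedenmalm \cite{BH} disproved this
with functions of nearly maximal growth. Aleman, Richter and Sundberg
\cite{ARS} showed that the cyclic vectors of $A^p$ are the $A^p$-outer
functions, a notion defined by comparing $\|qf\|$ with $\|qg\|$ for all
polynomials $q$ and all $g\in A^p$. To our knowledge, no necessary and
sufficient condition on the size of $f$ has been available for any $p$ and
$\beta$. We provide one here.

Write $z=e^{2\pi i(x+iy)}$, and let $\cD$ be the family of dyadic subintervals
of $[0,1)$. The Whitney box of $I\in\cD$ is $T(I)=I\times(|I|/2,|I|]$, in the
coordinates $(x,y)$. Put
\[
m(z)=|f(z)|^p(1-|z|^2)^\beta,\qquad m_I=\text{the average of $m$ over }T(I).
\]
Then $\sum_{I\in\cD}|I|m_I$ is comparable to $\|f\|^p$.

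\begin{definition}
A \emph{partition of unity} is a family $d=(d_I)_{I\in\cD}$ of nonnegative
numbers with $\sum_Id_I\one_I=1$ almost everywhere on $[0,1)$. Its
\emph{remainders} are $w_I=1-\sum_{J\supsetneq I}d_J$. Its
\emph{Carleson entropy}, its \emph{$f$-entropy} and its \emph{flux} through
generation $n$ are
\[
\kappa(d)=\sum_{I\in\cD}|I|d_I\log\frac1{|I|},\quad
E_f(d)=\sum_{I\in\cD}|I|d_I\log^+\frac{d_I}{m_I},\quad
\Phi_n(f,d)=\sum_{\substack{I\in\cD\\|I|=2^{-n}}}|I|w_I\log^+\frac1{m_I}.
\]
\end{definition}

Our main result reads as follows.

\begin{thmA}
Let $0<p<\infty$ and $\beta>0$. A zero-free function $f\in B^p_\beta$ is cyclic
if and only if $\Phi_n(f,d)\to0$ for every partition of unity $d$ with
$E_f(d)<\infty$.
\end{thmA}

In particular, cyclicity depends only on the numbers $m_I$, and only up to
bounded factors. The next theorem shows that Korenblum's conjecture misses
exactly one obstruction.

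\begin{thmB}
A zero-free function $f\in B^p_\beta$ is cyclic if and only if
\begin{enumerate}
\item[(i)] $\sigma_f=0$, and
\item[(ii)] every partition of unity of finite $f$-entropy has finite Carleson
entropy.
\end{enumerate}
For cyclic $f$, one even has $\kappa(d)\le C_f(1+E_f(d))$ for all $d$.
\end{thmB}

The partitions can be eliminated altogether. Let $I_+$ and $I_-$ be the halves
of $I$. Assign the value $\delta>0$ to all intervals of length $2^{-N}$, and
compute upwards by the rule
\begin{equation}\label{eq:rec}
S_I=m_I+\sqrt{S_{I_+}S_{I_-}} .
\end{equation}
Now let $N\to\infty$ and then $\delta\to0$. Both limits are monotone, and we
denote the result again by $S_I$. In the next statement distances are measured
on $\RR/\mathbb Z$. Its boundedness hypothesis can always be arranged by an
explicit outer factor that does not change $[f]$ (Lemma \ref{lem:norm}).

\begin{thmC}
Let $f\in B^p_\beta$ be zero-free, with $\sup_x\sum_{I\ni x}m_I<\infty$. Then
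$f$ is cyclic if and only if there is a constant $C$ such that, for all
$I\in\cD$,
\[
\log\frac1{m_I}\le C+C\sum_{J\in\cD,\ |J|=|I|}
\Big(\frac{|I|}{|I|+\operatorname{dist}(I,J)}\Big)^2\log^+\frac1{S_J}.
\]
\end{thmC}

The proofs pass through a Liouville equation. For $p=\beta=2$ it is the Gauss
curvature equation, which Kraus \cite{Kr} linked to Bergman zero sets. Ivrii
\cite{Iv} introduced its canonical solutions and proposed to use them to
parametrize the singly generated invariant subspaces of $B^2_2$. Proposition
\ref{prop:pde} belongs to that circle of ideas, and we claim no novelty for it
when $p=\beta=2$. The main new step is a two-sided comparison of the canonical
solution with dyadic entropy (Propositions \ref{prop:upper} and
\ref{prop:lower}). We borrow a kernel from Luecking \cite{Lu}, a convexity
argument from Marcus and V\'eron \cite{MV}, and Gordin's martingale
approximation \cite{Go}. Tangential curves were used in a similar spirit for
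zero sets by Seip \cite{Se}.

Section \ref{s:ex} illustrates the criteria by examples. In Section
\ref{s:norm} we normalize $f$ and collect Harnack estimates. Section
\ref{s:pde} relates cyclicity to the Liouville equation. The two halves of the
comparison occupy Sections \ref{s:upper} and \ref{s:lower}. Theorems A and B
are proved in Section \ref{s:cyc}, and Theorem C in Section \ref{s:rec}.
Constants implied by $\lesssim$ and $\asymp$ depend only on $p$ and $\beta$,
unless stated otherwise.

\section{Motivating examples}\label{s:ex}

Disjoint dyadic intervals covering almost all of $[0,1)$ define a partition of
unity with values $0$ and $1$. Its entropies are $\sum|I|\log(1/|I|)$ and
$\sum|I|\log^+(1/m_I)$. So the $f$-entropy is the Beurling--Carleson sum with
$|I|$ replaced, under the logarithm, by the local size of $f$. The two known
mechanisms of non-cyclicity appear as follows.

\begin{example}[Singular mass]
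Let $f=\exp\big(-\frac{1+z}{1-z}\big)$. For $k\ge1$, cut the set
$2^{-k-1}\le|x|\le2^{-k}$ into dyadic intervals of length $4^{-k}$. On these
intervals $\log^+(1/m_I)\lesssim k$, so the resulting partition has finite
$f$-entropy. However, $I=[0,2^{-n})$ has $w_I=1$ and $\log(1/m_I)\asymp2^n$ for
large $n$. The flux does not tend to zero, and $f$ is not cyclic.
\end{example}

\begin{example}[Maximal growth]
Let $n_1<n_2<\cdots$ and $\theta,A>0$. Suppose that the intervals of length
$2^{-n_k}$ with $m_I\ge k^{-A}$ fill at least a fraction $\theta$ of each dyadic
interval of length $2^{-n_{k-1}}$. The maximal such intervals with $k\ge k_0$
form a partition with $E_f(d)=O(\log k_0)$ and $\kappa(d)\ge n_{k_0}\log2$. By
Theorem B, $f$ is not cyclic, whatever $\sigma_f$ may be. Growth of this general
kind drives the construction in \cite{BH}.
\end{example}

Corollary \ref{cor:sparse} will give a complementary positive result.

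\section{Normalization and Harnack estimates}\label{s:norm}

From now on $f\in B^p_\beta$ is zero-free. Functions on $\DD$ are regarded as
$1$-periodic functions of $\zeta=x+iy$ in the upper half-plane $\HH$, and
$m_I,d_I,w_I$ are extended periodically to all dyadic $I\subset\RR$ with
$|I|\le1$. Let $x_I$ be the center of $I$, and set
\[
\zeta_I=x_I+i|I|,\qquad v_I=v(\zeta_I),\qquad
\pi_I(x)=\frac{|I|^2}{(|I|+|x-x_I|)^2},
\]
where $v$ is any function on $\HH$ other than $m$. We write $P_\zeta$ for the
Poisson kernel of $\HH$ and $G$ for its Green function, with $-\Delta G=\delta$.
Note that $P_\zeta\asymp\pi_I/|I|$ for $\zeta\in T(I)$. For a partition of unity,
\begin{equation}\label{eq:w}
|I|w_I=\sum_{J\subset I}|J|d_J,\qquad
\sum_{I\in\cD}|I|w_I=1+\frac{\kappa(d)}{\log2}.
\end{equation}
We also use that $gf\in[f]$ for $g\in H^\infty$, which follows from dominated
convergence applied to the Fej\'er means of $g$.

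\begin{lemma}\label{lem:norm}
For $0<\varepsilon<1$ there is an outer function $F$, $|F|\le1$, such that
$\sum_{I\ni x}m_I(Ff)\le\varepsilon$ for all $x$ and $[Ff]=[f]$. Moreover, for
every partition of unity $d$,
\[
E_f(d)\le E_{Ff}(d)\le E_f(d)+C_{f,\varepsilon},\qquad
\Phi_n(Ff,d)-\Phi_n(f,d)\to0 .
\]
\end{lemma}

\begin{proof}
Since $\sum_Im_I\one_I$ is integrable, $g=\log(1+\sum_Im_I\one_I)$ belongs to
$L^2(0,1)$. Let $h$ be its Poisson extension. On $T(I)$ we have
$h\ge c\log(1+s_I)$, where $s_I=\sum_{J\supset I}m_J$ and $c>0$ is absolute.
Define $F$ by $|F|^p=\varepsilon e^{-2h/c}$. Then
\[
\sum_{I\ni x}m_I(Ff)\le\varepsilon\sum_{I\ni x}\frac{m_I}{(1+s_I)^2}
\le\varepsilon .
\]
Let $F_k$ be the outer function with boundary modulus $\min(1,k|F|)$ and
$F_k(0)>0$. Then $F_k/F\in H^\infty$, so $F_kf\in[Ff]$, and $F_kf\to f$. Hence
$[Ff]=[f]$.

The nontangential maximal function $h^*$ is integrable, and Harnack's
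inequality gives
\[
0\le\log m_I(f)-\log m_I(Ff)\le C_\varepsilon(1+h^*(x)),\qquad x\in I .
\]
This proves the entropy bounds. The claim about the flux follows by dominated
convergence, because $\sum_{|I|=2^{-n}}w_I\one_I$ decreases to $0$ almost
everywhere.
\end{proof}

Put
\[
u=\log\frac1m,\qquad
\gamma=\Delta u=\frac{4\pi^2\beta}{\sinh^22\pi y}\le\frac\beta{y^2},\qquad
U(\zeta)=\int_\HH G(\zeta,\cdot)\,\gamma m\,dA ,
\]
and note that $\gamma\asymp y^{-2}$ for $y\le1$. Suppose that
$\sum_{I\ni x}m_I\le\varepsilon$ for all $x$. Subharmonicity of $|f|^p$ gives
$m\lesssim\varepsilon$. Applied on hyperbolic disks in $\DD$, it also gives
$m\le e^{C_0}U$, with $C_0=C_0(\beta)\ge0$. The measure $y\gamma m\,dA$ is a
Carleson measure with constant $O(\varepsilon)$, and
$G(\zeta,\zeta')\lesssim yy'/|\zeta-\bar\zeta'|^2$ outside the hyperbolic unit
disk around $\zeta$. Hence $U\lesssim\varepsilon$. We fix $\varepsilon$ so small
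that
\begin{equation}\label{eq:U}
e^{-C_0}m\le U\le e^{-C_0-2},
\end{equation}
and we call $f$ \emph{normalized} if $\sum_{I\ni x}m_I\le\varepsilon$ for all
$x$. Until Section \ref{s:cyc}, $f$ is assumed to be normalized.

Let $\cC$ be the class of smooth functions $v$ on $\DD$ with $v\ge1$ and
$0\le\Delta v\le\gamma$. It contains $u$. For a dyadic interval $J$, put
$\eta_J(x)=\frac18|J|\sin^2(\pi x/|J|)$.

\begin{lemma}\label{lem:H}
Let $v\in\cC$, and let all intervals below be dyadic of length at most $1$.
\begin{enumerate}
\item[(a)] The values of $v$ at points a bounded hyperbolic distance apart are
comparable. In particular, there is $K=K(\beta)\ge1$ with $v_I/K\le v\le Kv_I$
on $T(I)$.
\item[(b)] If $J\subset3J'$ and $|J|\le|J'|$, then $v_{J'}\lesssim(|J'|/|J|)v_J$.
\item[(c)] $\sum_{|J|=|I|}\pi_I(x_J)v_J\lesssim v_I$, the sum being over
$J\subset\RR$.
\item[(d)] $\int_Jv\big(x+i\max(\eta_J(x),t)\big)\,dx\lesssim|J|v_J$ for
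$0\le t\le|J|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h_t$ be the Poisson extension of $v(\cdot+it)$ to $\{y>t\}$. The Green
potential of $y^{-2}$ in that half-plane is $\log(y/t)$, so
\[
v\le h_t\le v+\beta\log(y/t).
\]
Recall that $v\ge1$. Parts (a) and (b) follow from Harnack's inequality for
$h_t$, with $t$ equal to half the smaller of the two heights. Part (c) follows
from (a) and the bound $h_{|I|/2}(\zeta_I)\lesssim v_I$.

For (d), rescale so that $J=[0,1)$. This preserves the bound
$0\le\Delta v\le\beta/y^2$. By Fatou's lemma we may assume $t>0$. The map
\[
\Psi(\zeta)=\zeta+it+\tfrac i{10}(1-e^{2\pi i\zeta})
\]
has bounded derivative on $\HH$, and
$\operatorname{Im}\Psi\gtrsim y+t+\sin^2\pi x$. So $v\circ\Psi$ is bounded, and
its Laplacian is $O((y+\sin^2\pi x)^{-2})$. The latter function is integrable
against $G(i,\cdot)$, because $\log\sin^2\pi x$ is locally integrable. The Riesz
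formula at $i$ now gives
\[
\int_0^1v(\Psi(x))\,dx\lesssim v(\Psi(i))+1\lesssim v_J .
\]
Finally, $x'=\operatorname{Re}\Psi(x)=x+\frac1{10}\sin2\pi x$ is a bi-Lipschitz
map of $[0,1]$ onto itself, and
$\operatorname{Im}\Psi(x)=t+\frac15\sin^2\pi x\asymp\max(\eta_J(x'),t)$. Now
apply (a).
\end{proof}

Applied to $u$, part (a) gives
\begin{equation}\label{eq:mu}
u_I/K\le\log(1/m_I)\le Ku_I .
\end{equation}

\section{A Liouville equation}\label{s:pde}

The function $u$ solves
\begin{equation}\label{eq:L}
\Delta v=\gamma me^v=\gamma e^{v-u}.
\end{equation}
We construct a second solution as a limit of bounded ones. Fix $M\ge C_0+2$. The
functions $M$ and $u$ are supersolutions. Since $\Delta U=-\gamma m$, the function
\[
\underline v^M=-\log(U+e^{-M})-C_0
\]
is a subsolution, and \eqref{eq:U} gives $1\le\underline v^M\le\min(M,u)$.

Solve \eqref{eq:L} on $\{|z|<r\}$ with boundary values $\min(M,u)$. By the
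comparison principle, the solution lies between $\underline v^M$ and
$\min(M,u)$. It decreases with $r$ and increases with $M$. Letting $r\to1$, we
get solutions $v^M$, and letting $M\to\infty$ we get the \emph{canonical
solution} $V$. The Laplacians involved are bounded by $\gamma$, so these limits
are smooth solutions by interior regularity. Thus
\[
v^M,V\in\cC,\qquad v^M\le M,\qquad v^M\uparrow V\le u,\qquad V\ge-\log U-C_0 .
\]
A Green potential tends to zero along almost every Brownian path. Therefore
\begin{equation}\label{eq:infty}
V\to\infty\ \text{ along almost every Brownian path, as it approaches the
boundary.}
\end{equation}

\begin{lemma}\label{lem:rho}
For each dyadic $I$, $|I|\le1$, there is a probability measure $\rho$ on
$\{0<y\le|I|/2\}$ with the following properties.
\begin{enumerate}
\item[(a)] $\int V\,d\rho\le V_I+C$, where $C=C(\beta)$.
\item[(b)] $d\rho\lesssim|I|^{-1}\pi_I(x)\,me^V\,dx\,dy/y$.
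\item[(c)] $s(\zeta_I)\le\int s\,d\rho$ for all $s$ subharmonic and bounded above
in $\HH$. In particular, $\int P_\zeta(x)\,d\rho(\zeta)=P_{\zeta_I}(x)$ for
almost every $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B_t$ be Brownian motion started at $\zeta_I$, and let $\tau$ be its exit
time from $\HH$. Put $\lambda=\one_{\{y\le|I|/2\}}\Delta V$ and
$A_t=\frac12\int_0^t\lambda(B_s)\,ds$. By It\^o's formula, the drift of
$e^{-A_t}(V(B_t)+1)$ is
\[
e^{-A_t}\big(\tfrac12(\Delta V-\lambda)(B_t)\,dt-V(B_t)\,dA_t\big).
\]
Let $\sigma$ be the time of reaching a small height $y>0$. Then
\[
\EE\,e^{-A_\sigma}(V(B_\sigma)+1)+\EE\int_0^\sigma V(B_t)e^{-A_t}dA_t
\le V_I+1+\int_{y>|I|/2}G(\zeta_I,\cdot)\,\gamma\,dA\le V_I+C .
\]
Let the height tend to $0$. By \eqref{eq:infty} and Fatou's lemma,
$A_\tau=\infty$ almost surely. Stop $B_t$ when $A_t$ reaches an independent
exponential variable of mean one. This happens before $\tau$, and we let $\rho$
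be the law of the stopped point. Then
$\int\varphi\,d\rho=\EE\int_0^\tau\varphi(B_t)e^{-A_t}dA_t$, so (a) holds.
Also $d\rho\le G(\zeta_I,\cdot)\lambda\,dA$, which gives (b). Optional stopping
gives (c); for the last assertion, apply it to $\pm s$ with $s$ bounded and
harmonic.
\end{proof}

\begin{proposition}\label{prop:pde}
The following are equivalent.
\begin{enumerate}
\item $f$ is cyclic.
\item There is a constant $C$ with $u_I\le CV_I$ for all $I\in\cD$.
\item $V=u$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1)$\Rightarrow$(2). Fix $I$, and let $a\in\DD$ correspond to $\zeta_I$. For a
polynomial $q$, Lemma \ref{lem:rho} and Jensen's inequality give
\[
p\log|q(a)|\le\int V\,d\rho+\log\int|q|^pe^{-V}d\rho
\le V_I+C+\log\frac{\|qf\|^p}{|I|}.
\]
Let $qf$ converge to $g(z)=\big((1-|a|^2)/(1-\bar az)\big)^{(\beta+2)/p}$.
Since $g(a)=1$ and $\|g\|^p\lesssim|I|^{\beta+1}$, we obtain $u_I\le V_I+C$.

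(2)$\Rightarrow$(3). By Lemma \ref{lem:H}(a) and compactness of $\{y\ge1\}$ in
$\DD$, we have $u\le C'V$ everywhere. Hence
$\tilde V=V-\delta(u-V)\ge V/2$ for some $\delta>0$. By convexity of the
exponential,
\[
\Delta\tilde V=\gamma m\big((1+\delta)e^V-\delta e^u\big)\le\gamma me^{\tilde V}.
\]
Thus $(v^M-\tilde V)^+$ is subharmonic and bounded. It tends to zero along almost
every Brownian path by \eqref{eq:infty}, so it vanishes. Letting $M\to\infty$
gives $V\le\tilde V$, that is, $u\le V$.

(3)$\Rightarrow$(1). Here we work in the variable $z\in\DD$, in which
$\gamma=4\beta(1-|z|^2)^{-2}$. The functions $\lambda^M=e^{v^M-u}\le1$ increase
to $1$. With $b_a(z)=(a-z)/(1-\bar az)$, define
\[
k^M(z)=\frac1{2\pi}\int_\DD\Big[\Big(\log|b_a(z)|+\frac{1-|b_a(z)|^2}2\Big)
+\frac{|z|^2(1-|a|^2)^2}{2|1-\bar az|^2}\Big]\lambda^M(a)\gamma(a)\,dA(a).
\]
The kernel equals $\log|b_a(z)|+(1-|a|^2)(1-|az|^2)/(2|1-\bar az|^2)$, whose
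second term is harmonic in $z$. It is $O((1-|a|)^2)$ as $|a|\to1$, locally
uniformly in $z$. Hence $\Delta k^M=\gamma\lambda^M=\Delta v^M$. As
$M\to\infty$, $k^M$ converges locally uniformly to a radial function with
Laplacian $\gamma$, that is, to $-\beta\log(1-|z|^2)$ plus a constant.

By M\"obius invariance, the integral of the modulus of the term in round
brackets against $\gamma\,dA$ is a finite constant. The other term is
nonnegative, and it is bounded below by a positive constant when $z\in T(I)$ and
$a\in T(J)$ with $J\supsetneq I$. Let $\lambda_J^M$ be the average of
$\lambda^M$ over $T(J)$. Then, for some $c>0$,
\[
k^M\ge-C\ \text{ on }\DD,\qquad
k^M\ge-C+c\sum_{J\supsetneq I}\lambda^M_J\ \text{ on }T(I).
\]
The function $v^M-k^M$ is therefore harmonic and bounded above. Choose
$q_M\in H^\infty$ with $|q_M|^p=e^{v^M-k^M}$ and $q_M(0)f(0)>0$. Then
\[
|q_Mf|^p(1-|z|^2)^\beta=\lambda^Me^{-k^M},
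\]
so $q_Mf$ converges locally uniformly to a positive constant. Since
$\lambda e^{-cs}\lesssim\int_s^{s+\lambda}e^{-ct}dt$ for $0\le\lambda\le1$, the
part of $\|q_Mf\|^p$ coming from $\{y\le2^{-n}\}$ is at most a constant times
\[
\sum_{I\in\cD,\ |I|\le2^{-n}}|I|\lambda^M_I
\exp\Big(-c\sum_{J\supsetneq I}\lambda^M_J\Big)
\lesssim\int_0^1\exp\Big(-c\sum_{J\ni x,\ |J|>2^{-n}}\lambda^M_J\Big)dx .
\]
The right side tends to $e^{-cn}$ as $M\to\infty$. Hence $q_Mf$ converges in
norm, and $f$ is cyclic.
\end{proof}

\section{From Brownian motion to dyadic partitions}\label{s:upper}

We now convert the measure $\rho$ into a partition of unity.

\begin{proposition}\label{prop:upper}
For every dyadic $I$, $|I|\le1$, there are numbers $d_J\ge0$, $J\subset I$, with
$\sum d_J\one_J=1$ almost everywhere on $I$ and
\[
\sum_{J\subset I}|J|d_J\log^+\frac{d_J}{m_J}\lesssim|I|V_I .
\]
\end{proposition}

The difficulty comes from the tails of the Poisson kernel, and the next lemma
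controls them. Let $\mathsf E_n$ be the operator of averaging over dyadic
intervals of length $2^{-n}$, $n\in\mathbb Z$. Put
$\mathsf A_ng(x)=2^n\int_{3J}g$, where $J\ni x$ is dyadic of length $2^{-n}$.

\begin{lemma}\label{lem:mart}
Let $l\ge0$, and let $g_n=\mathsf E_ng_n\in L^2(\RR)$ vanish for $n\le n_0$. Then
\[
\Big\|\sup_N\Big|\sum_{n\le N}(\mathsf A_{n-l}g_n-3g_n)\Big|\Big\|_2
\lesssim(l+1)\Big(\sum_n\|g_n\|_2^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $e_n=\mathsf A_{n-l}g_n-3g_n$ and $h=\mathsf E_{n-l}g_n$. For $s\ge l$,
$\mathsf E_{n-s}e_n$ is the average of the second difference
$h(\cdot+2^{l-n})-2h+h(\cdot-2^{l-n})$. Over an interval of length $2^{s-n}$,
this difference telescopes to the four values of $h$ next to the endpoints. Hence
$\|\mathsf E_{n-s}e_n\|_2\lesssim2^{(l-s)/2}\|g_n\|_2$. It follows that
$e_n=\sum_{s\ge0}e_{n,s}$, where
\[
e_{n,s}=(\mathsf E_{n-s}-\mathsf E_{n-s-1})e_n,\qquad
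\|e_{n,s}\|_2\lesssim\min(1,2^{(l-s)/2})\|g_n\|_2 .
\]
For fixed $s$, the $e_{n,s}$ are martingale differences. Apply Doob's inequality
and sum over $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Take $\rho$ from Lemma \ref{lem:rho}. For dyadic $J\subset\RR$ with
$|J|\le|I|/2$, put $k_J=|I|\rho(T(J))/|J|$. That lemma and Lemma \ref{lem:H}(a)
give
\begin{gather}
\sum_J|J|k_J=|I|,\qquad\sum_J|J|k_JV_J\lesssim|I|V_I,\qquad
k_J\lesssim m_Je^{KV_J},\label{eq:k1}\\
\sum_Jk_J\pi_J(x)\ge c_1>0\quad\text{for almost every }x\in I.\label{eq:k2}
\end{gather}
We may ignore intervals with $k_J=0$. By \eqref{eq:mu} and \eqref{eq:k1},
$u_J\lesssim V_J+\log^+(1/k_J)$.

Let $j_0=j_0(\beta)$ be a large integer, to be fixed below. Call $J$
\emph{heavy} if $k_J>2^{-j_0}e^{-V_J}$, and \emph{light} otherwise. A light
interval has \emph{class} $j\ge j_0$ if $2^{-j-1}<k_J\le2^{-j}$. Then
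\begin{equation}\label{eq:class}
u_J\lesssim_{j_0}V_J\ \text{ for heavy }J,\qquad
u_J\lesssim j\ \text{ for $J$ of class }j .
\end{equation}

\emph{Step 1: heavy intervals.} For $J'\subset I$, let $a_{J'}$ be the sum of
$k_J\pi_J(x_{J'})$ over the heavy $J$ with $|J|=|J'|$. For $x\in I$,
\begin{equation}\label{eq:heavy}
\sum_{J\text{ heavy}}k_J\pi_J(x)\lesssim\sum_{J'\ni x}a_{J'} .
\end{equation}
Lemma \ref{lem:H}(c) for $u$, together with \eqref{eq:class} and \eqref{eq:k1},
shows that
\[
\sum_{J'\subset I}|J'|a_{J'}u_{J'}\lesssim\sum_{J\text{ heavy}}|J|k_Ju_J
\lesssim_{j_0}|I|V_I .
\]

\emph{Step 2: exceptional intervals.} Fix $j\ge j_0$ and $l\ge0$. Let $g^j_n$ be
the sum of $k_J\one_J$ over the intervals of class $j$ and length $2^{-n}$. Then
$0\le g^j_n\le2^{-j}$ and $\sum_n\|g^j_n\|_2^2\le2^{-j}|I|$. Put
\[
\theta_{j,l}=\frac{2^l}{(l+1)^2j^2},\qquad
Z_N=\sum_{n\le N}\mathsf A_{n-l}g^j_n-3\sum_{n\le N-l}g^j_n .
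\]
If $j_0$ is large, then $3l2^{-j}\le\theta_{j,l}/2$ for all $j\ge j_0$ and
$l\ge0$. The function $Z_N$ is constant on dyadic intervals of length $2^{l-N}$.
Call such an interval $J'$ \emph{$(j,l)$-exceptional} if $N$ is the first index
with $Z_N>\theta_{j,l}$ on $J'$. For fixed $(j,l)$ these intervals are disjoint,
and they have three properties.

First, $|J'|<|I|$. Indeed, if $2^{l-N}\ge|I|$, then at most $l$ of the $g_n^j$
with $n\le N$ are nonzero, so $Z_N\le3l2^{-j}<\theta_{j,l}$.

Second, $Z_N>Z_{N-1}$ on $J'$, so $3J'$ contains an interval of class $j$ and
length $2^{-l}|J'|$. By Lemma \ref{lem:H}(b) and \eqref{eq:class},
$u_{J'}\lesssim2^lj$.

Third, $Z_N$ exceeds $\sum_{n\le N}(\mathsf A_{n-l}g^j_n-3g^j_n)$ by at most
$3l2^{-j}\le\theta_{j,l}/2$. By Lemma \ref{lem:mart} and Chebyshev's inequality,
the total length of the $(j,l)$-exceptional intervals is
$O(\theta_{j,l}^{-2}(l+1)^22^{-j}|I|)$.

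Let $b_{J'}=1$ if $J'\subset I$ is exceptional for some $(j,l)$, and $b_{J'}=0$
otherwise. Then
\[
\sum_{J'\subset I}|J'|b_{J'}u_{J'}\lesssim|I|\sum_{j,l}(l+1)^6j^52^{-j-l}
\lesssim|I| .
\]

\emph{Step 3: light intervals.} If $|J|=2^{-n}$, then
$\pi_J(x)\lesssim\sum_{l\ge0}2^{-l}\mathsf A_{n-l}\one_J(x)$. To see this, keep
only the first nonzero term on the right. It equals $4^{-l}$, and
$|J|+|x-x_J|\gtrsim2^l|J|$ for this $l$. If $x\in I$ lies in no exceptional
interval, we deduce that
\begin{equation}\label{eq:light}
\sum_{J\text{ light}}k_J\pi_J(x)
\lesssim\sum_{j,l}2^{-l}\Big(3\sum_ng^j_n(x)+\theta_{j,l}\Big)
\lesssim\sum_{J\ni x,\ J\text{ light}}k_J+\sum_{j\ge j_0}\frac1{j^2},
\end{equation}
with constants independent of $j_0$. We now fix $j_0$ so that the last sum
contributes less than $c_1/2$. For $J\subset I$, put $e_J=k_J$ if $J$ is light,
and $e_J=0$ otherwise. By \eqref{eq:k2}, \eqref{eq:heavy} and \eqref{eq:light},
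\[
\sum_{J\subset I}(a_J+b_J+e_J)\one_J\ge c_2>0\quad\text{almost everywhere on }I.
\]

\emph{Step 4: truncation.} Going down from $I$, define
\[
d_J=\min\Big(\frac{a_J+b_J+e_J}{c_2},\ 1-\sum_{J\subsetneq J'\subset I}d_{J'}\Big).
\]
Then $\sum d_J\one_J=1$ almost everywhere on $I$. If $a_J+b_J\ge e_J$, we use
$d_J\le1$ and \eqref{eq:mu} to get $\log^+(d_J/m_J)\lesssim u_J$. Otherwise
$d_J\lesssim k_J$, and \eqref{eq:k1} gives $\log^+(d_J/m_J)\lesssim V_J$. In both
cases
\[
d_J\log^+\frac{d_J}{m_J}\lesssim(a_J+b_J)u_J+e_JV_J .
\]
Summing, and using Steps 1 and 2 and \eqref{eq:k1}, completes the proof.
\end{proof}

\section{Green's formula and lower bounds for entropy}\label{s:lower}

Fix $I\in\cD$ and a partition of unity $d$ with $d_J=0$ for $|J|>|I|$. In this
section, sums run over dyadic $J\subset\RR$ with $|J|\le|I|$, and
\[
W_J=\frac{|J|}{|I|}\pi_I(x_J),\qquad\text{so that}\qquad\sum_JW_Jd_J\asymp1 .
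\]
Choose a smooth nonincreasing $\varphi$ with $\varphi=1$ on $[0,1]$ and
$\varphi=0$ on $[2,\infty)$. Put
\[
\varphi_J(x+iy)=\one_J(x)\,\varphi\big(y/\eta_J(x)\big),\qquad
\chi=1-\sum_Jd_J\varphi_J .
\]
Each $\varphi_J$ is smooth in $\HH$ and vanishes for $y\ge|J|/4$. Consequently
$\chi$ is smooth, $0\le\chi\le1$, and $\chi(x+iy)\ge w_J$ for $x\in J$ and
$y\ge|J|/4$. Also $\chi(x+it)\to0$ as $t\to0$, for almost every $x$.

Let $\zeta_0=x_I+2i|I|$ and $0\le t\le|I|/2$. Write $G_t$ for the Green function
of $\{y>t\}$ with pole $\zeta_0$, and put
$L_t\psi=2\nabla G_t\cdot\nabla\psi+G_t\Delta\psi$. For $t<y\le|I|$,
\begin{equation}\label{eq:Gt}
G_t\asymp(y-t)\frac{\pi_I(x)}{|I|},\qquad|\nabla G_t|\lesssim\frac{\pi_I(x)}{|I|}.
\end{equation}
Let $v\in\cC$ and $t>0$. Apply the Riesz formula in $\{y>t\}$ to $\chi v$, and
integrate the term containing $\nabla v$ by parts. As $\chi(\zeta_0)=1$, this
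gives
\begin{equation}\label{eq:green}
v(\zeta_0)+\int_{y>t}G_t\chi\Delta v\,dA
=\int_\RR P_{\zeta_0-it}(x)(\chi v)(x+it)\,dx
-\sum_Jd_J\int_{y>t}vL_t\varphi_J\,dA .
\end{equation}
The derivatives of $\varphi_J$ are supported where $\eta_J\le y\le2\eta_J$. There
$|\nabla\varphi_J|\lesssim\eta_J^{-1}$ and $|\Delta\varphi_J|\lesssim\eta_J^{-2}$,
so $|L_t\varphi_J|\lesssim\pi_I(x_J)/(|I|\eta_J)$ by \eqref{eq:Gt}. Lemma
\ref{lem:H}(a) and (d) therefore yield
\begin{equation}\label{eq:err}
\int_\HH v\,\sup_t\big(\one_{\{y>t\}}|L_t\varphi_J|\big)\,dA\lesssim W_Jv_J .
\end{equation}

\begin{proposition}\label{prop:lower}
Let $v\in\cC$ solve \eqref{eq:L}, and let $\lambda_J$ be the average of $me^v$
over $T(J)$. If $2^{-n}\le|I|$, then
\[
v_I+\sum_{|J|>2^{-n}}W_J(d_Jv_J+w_J\lambda_J)\lesssim
1+\sum_{|J|>2^{-n}}W_Jd_J\log^+\frac{d_J}{m_J}+\sum_{|J|=2^{-n}}W_Jw_Jv_J .
\]
\end{proposition}

\begin{proof}
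Use \eqref{eq:green} with $t=2^{-n-1}$. Only intervals with $|J|>2^{-n}$ affect
$\chi$ on $\{y\ge t\}$. On their Whitney boxes we have $y\ge2t$ and $\chi\ge w_J$.
By \eqref{eq:Gt}, the integral on the left of \eqref{eq:green} is therefore at
least a constant times $\sum_{|J|>2^{-n}}W_Jw_J\lambda_J$.

If $x\in J'$ and $|J'|=2^{-n}$, then
\[
\chi(x+it)=w_{J'}+\sum_{J\ni x,\ |J|>2^{-n}}d_J\big(1-\varphi_J(x+it)\big).
\]
The last bracket vanishes unless $\eta_J(x)<t$. So Lemma \ref{lem:H}(d) bounds
the contribution of $J$ to the boundary integral by $O(W_Jd_Jv_J)$. Together
with \eqref{eq:err}, this gives
\begin{equation}\label{eq:pre}
v_I+\sum_{|J|>2^{-n}}W_Jw_J\lambda_J\le
C_1\sum_{|J|>2^{-n}}W_Jd_Jv_J+C_1\sum_{|J|=2^{-n}}W_Jw_Jv_J .
\end{equation}

We have $\lambda_J\ge m_Je^{v_J/K}$. Apply Young's inequality
$ds\le d\log(d/b)+be^s$ with $s=v_J/K$ and $b=\delta w_Jm_J$, where $0<\delta<1$.
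For $d_J>0$ we get
\begin{equation}\label{eq:young}
d_Jv_J\le Kd_J\log^+\frac{d_J}{m_J}+Kd_J\log\frac1{\delta w_J}
+K\delta\,w_J\lambda_J .
\end{equation}
For fixed $x$, the intervals $(w_J-d_J,w_J]$ with $J\ni x$ are disjoint subsets
of $(0,1]$. Hence
\[
\sum_{J\ni x}d_J\log\frac1{w_J}\le\int_0^1\log\frac1s\,ds=1,
\]
and so $\sum_JW_Jd_J\log(1/w_J)\lesssim1$. Take $\delta=1/(2KC_1)$, where we may
assume $C_1\ge1$. Insert \eqref{eq:young} in \eqref{eq:pre} and absorb the terms
$W_Jw_J\lambda_J$, whose sum is finite, on the left. This bounds $v_I$ and
$\sum W_Jw_J\lambda_J$. A second use of \eqref{eq:young} bounds $\sum W_Jd_Jv_J$.
\end{proof}

\section{Conditions for cyclicity}\label{s:cyc}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{lem:norm}, we may assume that $f$ is normalized.

Suppose first that $f$ is cyclic and $E_f(d)<\infty$. By Proposition
\ref{prop:pde}, $v^M\uparrow u$. We use Section \ref{s:lower} with $I=[0,1)$, so
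that the weights of the integer translates of $J$ add up to a number comparable
to $|J|$. Apply Proposition \ref{prop:lower} to $v^M$. Its last term tends to
zero as $n\to\infty$, because $v^M$ is bounded. Next let $M\to\infty$, so that
$me^{v^M}\uparrow1$. Monotone convergence gives
\begin{equation}\label{eq:finite}
\sum_{J\in\cD}|J|d_Ju_J+\sum_{J\in\cD}|J|w_J\lesssim1+E_f(d).
\end{equation}

Let $t\to0$ in \eqref{eq:green} with $v=v^M$. The boundary integral tends to zero
by bounded convergence. The integral on the left converges monotonically, and the
last sum converges by \eqref{eq:err}. Thus
\[
v^M(\zeta_0)+\int_\HH G_0\chi\Delta v^M\,dA
=-\sum_Jd_J\int_\HH v^ML_0\varphi_J\,dA .
\]
Now let $M\to\infty$. On the left, $\Delta v^M\uparrow\Delta u$. On the right,
dominated convergence applies, by \eqref{eq:err} for $u$ and \eqref{eq:finite}.
So the same identity holds for $u$, with both sides finite. Compare it with
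\eqref{eq:green} for $v=u$, and let $t\to0$ using the same convergence theorems.
We find that
\[
\int_\RR P_{\zeta_0-it}(x)(\chi u)(x+it)\,dx\to0 .
\]
For $t=2^{-n-1}$, this integral is at least a constant times $\Phi_n(f,d)$, by
Lemma \ref{lem:H}(a) and \eqref{eq:mu}. Hence $\Phi_n(f,d)\to0$.

Conversely, suppose that the flux tends to zero for every partition of finite
$f$-entropy. Fix $I\in\cD$, and apply Proposition \ref{prop:upper} to each
interval in $\cD$ of length $|I|$. Together, these families form a partition of
unity $d$ with $E_f(d)<\infty$. By Lemma \ref{lem:H}(c),
\[
\sum_JW_Jd_J\log^+\frac{d_J}{m_J}\lesssim\sum_{|J|=|I|}\pi_I(x_J)V_J\lesssim V_I .
\]
Proposition \ref{prop:lower} with $v=u$ now gives
$u_I\lesssim V_I+\Phi_n(f,d)/|I|$ for all large $n$. Therefore
$u_I\lesssim V_I$, and $f$ is cyclic by Proposition \ref{prop:pde}.
\end{proof}

\begin{proof}[Proof of Theorem B]
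If $f$ is cyclic, then it is cyclic in every larger space $B^p_{\beta'}$, so (i)
holds by \eqref{eq:Kor}. The bound $\kappa(d)\le C_f(1+E_f(d))$ follows from
\eqref{eq:finite}, \eqref{eq:w} and Lemma \ref{lem:norm}.

Conversely, assume (i) and (ii). By \eqref{eq:Kor}, $f$ is cyclic in some
$B^p_{\beta'}$ with $\beta'>\beta$. The averages $m'_I$ formed with $\beta'$
satisfy
\[
c\,|I|^{\beta'-\beta}m_I\le m_I'\le m_I
\]
for some $c>0$. Let $E_f(d)<\infty$. Then $\kappa(d)<\infty$, so the entropy of
$d$ formed with $m'_I$ is finite too. By Theorem A, the flux formed with $m'_I$
tends to zero. It dominates $\Phi_n(f,d)$, so Theorem A shows that $f$ is cyclic
in $B^p_\beta$.
\end{proof}

As an application, Korenblum's conjecture is true when the boxes of nearly
maximal growth can be avoided with a definite probability.

\begin{corollary}\label{cor:sparse}
Let $f\in B^p_\beta$ be zero-free, and let $\epsilon,\theta>0$. Suppose that for
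each $I\in\cD$, the intervals $J\subsetneq I$ with $m_J\ge|J|^\epsilon$ cover a
set of measure at most $(1-\theta)|I|$. Then $f$ is cyclic if and only if
$\sigma_f=0$.
\end{corollary}

\begin{proof}
We verify (ii). Let $E_f(d)<\infty$, and let $\sum'$ denote summation over
$J\in\cD$ with $m_J<|J|^\epsilon$. For such $J$, either $d_J\le|J|^{\epsilon/2}$
or $\log(d_J/m_J)\ge\frac\epsilon2\log(1/|J|)$. Hence
$\sum'|J|d_J\log(1/|J|)<\infty$. Integrate the identity
$w_I-d_I=\sum_{J\subsetneq I}d_J\one_J$ over the uncovered part of $I$. This gives
$\theta|I|(w_I-d_I)\le\sum'_{J\subsetneq I}|J|d_J$. Summing over $I$ and using
\eqref{eq:w}, we get $\kappa(d)<\infty$.
\end{proof}

\section{A recursive algorithm}\label{s:rec}

Let $S^{\delta,N}_I$ be the numbers produced by \eqref{eq:rec} from the value
$\delta$ at generation $N$. They increase with $N$ and with $\delta$. By the
inequality of arithmetic and geometric means, they are at most
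$\delta+\sup_x\sum_{I\ni x}m_I$. For $w\ge0$ and $a,b>0$,
\[
\min_{0\le d\le w}\Big(d\log\frac da+(w-d)\log\frac{w-d}b\Big)
=w\log\frac w{a+b}.
\]
Induction over the generations therefore shows that
\begin{equation}\label{eq:gibbs}
|I|\log\frac1{S^{\delta,N}_I}=\min\Big(\sum_{J\subset I,\ |J|>2^{-N}}
|J|d_J\log\frac{d_J}{m_J}+\sum_{J\subset I,\ |J|=2^{-N}}
|J|w_J\log\frac{w_J}\delta\Big).
\end{equation}
The minimum is over all $d_J\ge0$ whose remainders
$w_J=1-\sum_{J\subsetneq J'\subset I}d_{J'}$ are nonnegative.

\begin{proof}[Proof of Theorem C]
Multiplying $f$ by a constant rescales $m_I$ and $S_I$ by the same factor, so we
may assume that $f$ is normalized. By \eqref{eq:mu}, the condition in the theorem
then says that, for some constant $C$ and all $I$,
\begin{equation}\label{eq:C}
u_I\le C+C\sum_{J\subset\RR,\ |J|=|I|}\pi_I(x_J)\log^+\frac1{S_J}.
\end{equation}

Use the family from Proposition \ref{prop:upper} as a competitor in
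\eqref{eq:gibbs}. For $\delta<1$, the second sum is at most
$\log(1/\delta)\sum|J|w_J$, which tends to zero as $N\to\infty$. Hence
$\log^+(1/S_J)\lesssim V_J$ for all $J$. By Lemma \ref{lem:H}(c) and Proposition
\ref{prop:pde}, \eqref{eq:C} implies that $f$ is cyclic.

For the converse, fix $I$ and $M$, and put $\delta=e^{-M}$. Below each interval
of length $|I|$, take the minimizer in \eqref{eq:gibbs}. Complete these families
to a partition of unity by setting $d_J=w_J$ in generation $N$. We have
\[
d_J\log^+\frac{d_J}{m_J}\le d_J\log\frac{d_J}{m_J}+m_J,\qquad
w_Jv^M_J\le w_JM\le w_J\log\frac{w_J}\delta+1,
\]
and $\sum_{J'\subset J}|J'|m_{J'}\le|J|$ for every $J$. So Proposition
\ref{prop:lower}, with $v=v^M$ and $n=N$, yields
\[
v^M_I\lesssim1+\sum_{|J|=|I|}\pi_I(x_J)\log^+\frac1{S_J^{\delta,N}} .
\]
Let $N\to\infty$, and note that $\lim_NS_J^{\delta,N}\ge S_J$. Then let
$M\to\infty$. We obtain \eqref{eq:C} with $V_I$ in place of $u_I$. If $f$ is
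cyclic, then $V=u$, and the proof is complete.
\end{proof}

\begin{remark}
For $p=2$ and $\beta=-\alpha$, each of Theorems A, B and C decides whether the
optimal approximants of a zero-free $f\in D_\alpha$, $\alpha<0$, satisfy
$\|p_nf-1\|_\alpha\to0$. By \cite[Theorem 5.1]{BKLSS}, they also decide whether
$p_n(0)\to1/f(0)$. The recursion \eqref{eq:rec} plays the part that Levinson's
algorithm plays in \cite[Theorem 6.1]{BKLSS}. Its input is the local size of $f$,
however, and we do not obtain a criterion in terms of the zeros of $p_n$.
\end{remark}

\end{document}
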